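\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\slack}{slack}
\DeclareMathOperator{\res}{res}

\title{An approximation scheme for assignments and flows with a budget}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the assignment problem, and more generally the minimum-cost integer
flow problem, with one additional linear constraint. We give a deterministic
polynomial-time approximation scheme (PTAS) that never violates this constraint.
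All numbers, including the capacities, may be encoded in binary. Such schemes
have been known for shortest paths and spanning trees since the 1990s. For
assignments we are not aware of an earlier polynomial-time algorithm, even a
randomized one, with a ratio below $2$.

The roles of objective and constraint can be exchanged. In particular, given a
bipartite graph with red and blue edges and arbitrary costs, we find a perfect
matching that has between $(1-\eps)k$ and $(1+\eps)k$ red edges and is at most
as expensive as the best perfect matching with exactly $k$ red edges. The key
step is a structural result: if a flow cannot be improved along short cycles,
then we can compute a cut that splits the unknown optimal solution in a
balanced way and on which the two flows differ in only a constant number of
units.

As applications, we obtain approximation schemes for assignment with upgrades
under arbitrary costs, for scheduling with an upgrade budget on unrelated
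machines, and for disjoint restricted shortest paths.
\end{abstract}

\section{Introduction}

Suppose that we want to assign customers to suppliers, one customer per
supplier. There may be several ways in which a supplier can serve a customer,
for example with or without an upgrade of its facilities. Each of these options
has a cost and uses up some amount of a common resource. The \emph{budgeted
assignment problem} asks for a cheapest assignment that stays within a given
budget for the resource. In other words, we are given a bipartite multigraph
with two numbers on each edge, and we seek a perfect matching that minimizes
the sum of the first numbers subject to a bound on the sum of the second ones.
The problem contains the knapsack problem and is therefore NP-hard.

Armbruster, Rohwedder, Weltge, Wiese, and Zhang~\cite{ARWWZ} identified a case
that can be solved exactly. There, the graph is complete, each cost is the
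product of a number attached to the supplier and a number attached to the
customer, and at most $k$ suppliers may be upgraded. They prove that the natural
linear program (LP) then has an optimal integral vertex. They also show that
this property is fragile. It fails if one pair is forbidden, if customers can be
upgraded as well, or if there are two groups of suppliers with separate budgets.
For arbitrary costs one arrives at the \emph{minimum-cost exact matching
problem}, in which we seek a cheapest perfect matching with exactly $k$ red
edges. Whether it can be solved in polynomial time for binary encoded costs is
open~\cite{ARWWZ,Maalouly}.

It is thus natural to ask how well one can do in polynomial time without any
assumption on the graph or on the numbers. For other basic problems the answer
is classical. With one budget, there is a fully polynomial-time approximation
scheme for shortest paths~\cite{Hassin} and a PTAS for spanning
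trees~\cite{RaviGoemans}. There is also a PTAS for budgeted maximum-weight
matching~\cite{BBGS}, but it discards edges and so does not return a perfect
matching. For perfect matchings, the algebraic algorithm of Mulmuley, Vazirani,
and Vazirani~\cite{MVV} gives a randomized scheme that loses a factor $1+\eps$
in the objective \emph{and} in the budget~\cite{PY}. This approach needs both
sets of numbers to be small, so it has to round both of them.

The known combinatorial methods lose a factor of $2$. An optimal LP solution
lies between two perfect matchings that differ in a single cycle. This cycle may
account for the entire budget, and it cannot be applied in part. For the special
case of disjoint paths with a bound on their total delay, Guo, Liao, Shen, and
Li~\cite{GLSL} obtain the ratio $2$ in pseudopolynomial time, and the ratio
$2+\eps$ in polynomial time if the delay bound may be exceeded by a factor
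$1+\eps$.

\subsection{Our contribution}

We give a deterministic PTAS for the budgeted assignment problem. It works for
integer flows with arbitrary capacities, and it provides a stronger guarantee.
Call one of the two linear functions the \emph{cost} and the other one the
\emph{weight}, where only the weight has to be non-negative. For each fixed
$\eps>0$ we compute in polynomial time a list of flows with the following
property: for \emph{every} flow $x^*$, the list contains a flow whose cost is at
most that of $x^*$ and whose weight is within a factor $1\pm\eps$ of that of
$x^*$ (Theorem~\ref{thm:main}). If the budgeted resource plays the role of the
cost, this is a PTAS. If it plays the role of the weight, we attain the optimal
objective value while exceeding the budget by a factor of at most $1+\eps$.

Our algorithm starts with a flow of minimum weight. It repeatedly improves a
Lagrangian objective along \emph{short} cycles, i.e., cycles that add little
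weight. Since the weight rises only in small steps, we cannot jump over the
desired value. However, the search may get stuck because all improving cycles
are long. Our main insight is that getting stuck reveals information about the
unknown optimal flow $x^*$. We compute polynomially many cuts, one of which has
a constant fraction of the weight of $x^*$ on each side and is crossed only a
constant number of times by the difference between $x^*$ and the current flow.
Hence, we can guess $x^*$ on all edges of this cut, which splits the instance
into two parts. Each split separates a constant fraction of the weight of $x^*$,
so after constantly many splits the search cannot get stuck again.

The difficulty is to find the cut. Cuts with few crossings usually come from a
metric in which the unknown cycles are short. Here, the residual graph has
negative cycles, and the costs may live on polynomially many different scales.
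We show that near any root vertex, the absence of short negative cycles yields a
metric for each scale. If no ball of this metric is a suitable cut, then the
long cycles of the unknown difference are well connected to a common vertex.
This vertex can then serve as the root for the next finer scale. A negative
cycle cannot survive all scales, so at some scale we find the cut.

The same structural result applies to several budgets. For any number of them,
we attain the optimal cost of a bipartite perfect matching up to an additive
violation of $\eps n$, where $n$ is the number of vertices and the coefficient
vector of each edge has norm at most one (Theorem~\ref{thm:several}). Together,
our two theorems apply to all three extensions from~\cite{ARWWZ} mentioned
above. We do not settle the complexity of minimum-cost exact matching itself.
This would follow if our running time were polynomial in $1/\eps$, but it has
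$1/\eps^5$ in the exponent.

\subsection{Other related work}

{\bf Exact Matching.}
Without costs, exact matching is in randomized polynomial time~\cite{MVV}.
Recent preprints give a deterministic polynomial-time algorithm for bipartite
graphs~\cite{Du} and a deterministic subexponential-time algorithm for general
graphs~\cite{Goel}. These algorithms are algebraic and do not handle binary
encoded costs. Improvement along cycles that add few red edges was used by
El~Maalouly~\cite{Maalouly} to obtain between $k/2$ and $3k/2$ red edges, and by
D\"urr, El~Maalouly, and Wulf~\cite{DEW} to obtain between $k/3$ and $k$. The
latter paper also contains the idea that a graph without short improving cycles
is rigid, so that guessing an edge helps. Our structural result can be seen as a
quantitative form of this idea for arbitrary costs.

{\bf \noindent Budget Constraints.}
Budgeted matching and matroid intersection admit efficient approximation schemes
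when the solution need not be perfect or a common base~\cite{DKS}, and there are
randomized schemes for several budgets~\cite{CVZ}. For perfect matchings with
two strict budgets, no approximation is possible unless P${}={}$NP~\cite{GZ}.
Fractional flows with a budget are studied in~\cite{HKT}. Lists that are exact
in one criterion and approximate in the others are known as one-exact Pareto
sets~\cite{HBRTV}.

{\bf \noindent Cycle Canceling.}
Our local search combines known ingredients. The Lagrangian multiplier is the
slope towards a guessed optimum, as in~\cite{GLSL}. Large capacities are handled
by reciprocal residual capacities, as in Wallacher's minimum ratio
canceling (see~\cite{MS}). Cycles of bounded length are also used in recent work
on submodular maximization over perfect matchings~\cite{CRSVZ}. Finally,
obtaining a cut from a ball of a suitable radius is a standard technique, see
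e.g.~\cite{LR}.

\section{Basic definitions and LP-formulation}\label{sec:basic}

We are given a directed multigraph $G=(V,E)$ without loops, with $n$ vertices and
$m$ edges. We are also given supplies $b\in\Z^V$, bounds $\ell,u\in\Z^E$ with
$0\le\ell\le u$, \emph{costs} $c\in\Z^E$, and \emph{weights}
$w\in\Z^E_{\ge0}$. We denote by $L$ the binary encoding length of the input. A
\emph{flow} is an \emph{integer} vector $x\in\Z^E$ with
\begin{equation}\label{eq:flow}
  x(\delta^+(v))-x(\delta^-(v))=b_v\quad\forall v\in V,
  \qquad\qquad \ell\le x\le u .
\end{equation}
We write $c(x)=\sum_e c_ex_e$ and $w(x)=\sum_e w_ex_e$. Perfect matchings in a
bipartite graph are the special case in which all edges point from left to
right, $\ell=0$, $u=1$, and $b$ is $1$ on the left and $-1$ on the right. To
\emph{fix} an edge $e$ to an integer in $[\ell_e,u_e]$ means to set both of its
bounds to this value.

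\paragraph{Linear program.}
The natural relaxation minimizes $c(x)$ over the real solutions
of~\eqref{eq:flow} that satisfy $w(x)\le k$. Its optimal solution can be
misleading, even if all weights are $0$ or $1$. For example, suppose that we must
send one unit along one of three disjoint paths with weights $0,k,2k$ and costs
$3,2,0$. The LP takes half of the first and half of the third path. The first
path is more expensive than the optimum, and the third one uses twice the budget.

\paragraph{Residual graph.}
Let $x$ be a flow. The \emph{residual graph} $D_x$ has vertex set $V$. For each
edge $e$ with $x_e<u_e$ it has a \emph{forward} arc parallel to $e$, with
residual capacity $u_e-x_e$. For each edge $e$ with $x_e>\ell_e$ it has a
\emph{backward} arc opposite to $e$, with residual capacity $x_e-\ell_e$. Fixed
edges yield no arcs. All paths, walks, and cycles are directed, and paths and
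cycles do not repeat vertices. For a cycle $C$ of $D_x$, let $\chi(C)\in\Z^E$ be
the change of the flow caused by sending one unit along $C$.

If $x^*$ is another flow, then by flow decomposition there is a multiset $H$ of
cycles of $D_x$ that uses the forward arc of each edge $e$ exactly
$\max\{x^*_e-x_e,0\}$ times and its backward arc exactly $\max\{x_e-x^*_e,0\}$
times. We call $H$ a \emph{decomposition} of $x^*-x$. The arcs of a walk or of a
multiset of cycles are always counted with multiplicity. For a function $a$ on
the arcs, $a(H)$ is the sum over the arcs of $H$. For a vertex set $X$, we denote
by $H[X]$ the arcs of $H$ with both ends in $X$.

We will give each arc a non-negative \emph{size}. Walks of bounded size can be
optimized by a standard dynamic program, which we describe in
Appendix~\ref{sec:deferred}.

\begin{lemma}\label{lem:dp}
Let $D$ be a digraph with rational arc costs $a$ and sizes $s\ge0$ that are
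multiples of $1/N$, and let $\sigma\le1$. In time polynomial in $N$ and the
encoding length, we can find a cycle $C$ with $s(C)\le\sigma$ and $a(C)<0$ if
there is one. If there is none, then every closed walk of size at most $\sigma$
has non-negative cost, and in the same time we can compute a cheapest walk of
size at most $\sigma/2$ between any two vertices.
\end{lemma}

\section{The approximation scheme}\label{sec:scheme}

In this section, we prove our main result.

\begin{theorem}\label{thm:main}
For any $\eps\in(0,1]$, a deterministic algorithm computes in time
$L^{O(1/\eps^5)}$ a list of flows such that for every flow $x^*$ the list
contains a flow $x$ with
\[
  c(x)\le c(x^*)\qquad\text{and}\qquad |w(x)-w(x^*)|\le\eps\cdot w(x^*).
\]
\end{theorem}

Choosing the best feasible member of the list gives the following.

\begin{corollary}\label{cor:ptas}
Let $z$ and $k$ be part of the input.
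\begin{itemize}
\item[a)] There is a PTAS for minimizing, and for maximizing, $w(x)$ over all
flows with $c(x)\le z$.
\item[b)] Suppose that some flow has weight at most $k$. For fixed $\eps>0$, we
can compute in polynomial time a flow of weight at most $(1+\eps)k$ that is at
most as expensive as every flow of weight at most $k$.
\end{itemize}
\end{corollary}

We may assume that $1/\eps$ is an integer. We first reduce the theorem to the
case in which we know the cost of $x^*$ and roughly its weight. Given integers
$k\ge1$ and $z$, we call a flow $x$
\begin{itemize}
\item a \emph{target} if $c(x)\le z$ and $(1-\eps)k\le w(x)\le k$, and
\item \emph{good} if $c(x)\le z$ and $(1-3\eps)k\le w(x)\le(1+2\eps)k$.
\end{itemize}

\begin{lemma}\label{lem:decision}
There is an algorithm with running time $L^{O(1/\eps^5)}$ that, given $k$ and $z$
of polynomial encoding length, either returns a good flow or fails. It does not
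fail if a target exists.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Lemma~\ref{lem:decision}]
We put a cheapest flow of weight $0$ on the list, if there is one. This is an
ordinary minimum-cost flow problem. Let $Z=\sum_e|c_e|u_e$. For each of the
values $k=\lfloor(1+\eps)^i\rfloor\le 2w(u)$ with $i\ge0$, we run the algorithm
of the lemma with $z=Z$. Suppose that it succeeds. It necessarily fails for
$z=-Z-1$, so binary search finds a value $z$ for which it succeeds while it fails
for $z-1$. We put the flow returned for $z$ on the list.

Let $x^*$ be a flow with $w(x^*)\ge1$. One of our values $k$ satisfies
$w(x^*)\le k\le(1+\eps)w(x^*)$. For this $k$, the flow $x^*$ is a target whenever
$z\ge c(x^*)$. Hence the binary search ends with $z\le c(x^*)$. The resulting
flow satisfies $c(x)\le c(x^*)$ and $|w(x)-w(x^*)|\le3\eps k\le6\eps\,w(x^*)$.
The theorem follows by rescaling $\eps$.
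\end{proof}

From now on, $k$ and $z$ are fixed. Let $\sigma:=\eps/2$ and $N:=2n/\eps$. In any
residual graph, the forward arc of an edge $e$ gets the size
$\lfloor Nw_e/k\rfloor/N$, and each backward arc gets the size $0$. We denote
the sizes by $s$. Thus, the size measures the weight that is \emph{added} and
ignores the weight that is removed. A cycle has at most $n$ arcs, and so
\begin{equation}\label{eq:step}
  s(C)\le\sigma\qquad\Longrightarrow\qquad
  w(\chi(C))\le(\sigma+n/N)\,k=\eps k .
\end{equation}
Moreover, let $x^*$ be a target and $H$ a decomposition of $x^*-x$. Since
$x\ge0$, the forward arc of $e$ is used at most $x_e^*$ times. Hence, for every
$X\subseteq V$,
\begin{equation}\label{eq:size}
  s(H[X])\ \le\ \frac1k\sum_{e\text{ with both ends in }X}w_ex^*_e\ \le\ 1 .
\end{equation}

Our first tool is a local search, which we analyze in Section~\ref{sec:search}.

\begin{lemma}\label{lem:search}
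In time polynomial in $L$ and $1/\eps$, we can do one of the following:
\begin{itemize}
\item[a)] assert that there is no target,
\item[b)] compute a good flow, or
\item[c)] compute a flow $x$ and rational costs $a$ for the arcs of $D_x$ such
that $a(C)\ge0$ for each cycle $C$ with $s(C)\le\sigma$, but $a(H)<0$ for each
target $x^*$ and each decomposition $H$ of $x^*-x$.
\end{itemize}
\end{lemma}

In case c) we would like to split the instance. Given $\sigma\in(0,1]$ with
$1/\sigma\in\Z$, we define
\[
  \beta:=\sigma/200,\qquad \delta:=\beta^2,\qquad \gamma:=\beta^3/8,\qquad
  f:=3/\beta^2 .
\]

\begin{definition}
Let $H$ be a multiset of cycles in a digraph with vertex set $U$ and arc sizes
$s$. A set $X\subseteq U$ \emph{splits} $H$ if at most $f$ arcs of $H$ leave $X$,
and both $s(H[X])$ and $s(H[U\setminus X])$ are at least $\gamma$.
\end{definition}

The following lemma is the heart of our argument, and we prove it in
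Section~\ref{sec:cut}. Note that the algorithm in it does not know $H$.

\begin{lemma}[Cut lemma]\label{lem:cut}
Let $D$ be a digraph with rational arc costs $a$ and with sizes $s$ that are
multiples of $1/N$ in $[0,\gamma]$. Suppose that $a(C)\ge0$ for each cycle $C$
with $s(C)\le\sigma$. In time polynomial in $N$ and the encoding length, we can
compute a family $\mathcal X$ of vertex sets such that every finite multiset $H$
of cycles with $s(H)\le1$ and $a(H)<0$ is split by some $X\in\mathcal X$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decision} assuming
Lemmas~\ref{lem:search} and~\ref{lem:cut}]
We describe the algorithm in terms of guesses about a fixed target $x^*$. The
actual algorithm enumerates all possibilities. It only ever fixes edges, so every
flow that it finds is a flow of the original instance.

The total flow of $x^*$ on edges with $w_e>\gamma k$ is less than $1/\gamma$. We
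guess $x^*$ on these edges and fix them accordingly, for which there are at most
$(m+1)^{1/\gamma}$ options. Afterwards, every residual arc has size at most
$\gamma$.

We maintain a partition $\mathcal P$ of $V$ such that all edges between different
parts are fixed. Initially, $\mathcal P=\{V\}$. In each round, we apply
Lemma~\ref{lem:search} to the current instance. If all guesses were correct, then
$x^*$ is still a target, so case a) does not occur. In case b) we are done.

In case c), let $H$ be a decomposition of $x^*-x$. Each cycle of $H$ lies within
one part of $\mathcal P$. Thus $a(H[U])<0$ for some $U\in\mathcal P$, and we
guess this part. We apply the cut lemma to the subgraph of $D_x$ induced by $U$.
By~\eqref{eq:size}, some $X\in\mathcal X$ splits $H[U]$, and we guess this set.
Since $H[U]$ consists of cycles, it enters $X$ as often as it leaves $X$.
Therefore, the values $|x^*_e-x_e|$ on the edges between $X$ and $U\setminus X$
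sum to at most $2f$. We guess $x^*$ on all these edges, for which there are at
most $(2m+1)^{2f}$ options, and fix them. Then we replace $U$ by $X$ and
$U\setminus X$ in $\mathcal P$ and start the next round.

By~\eqref{eq:size}, the flow $x^*$ has weight at least $\gamma k$ inside every
part that we create. Since $w(x^*)\le k$, there can never be more than $1/\gamma$
parts. Hence, correct guesses lead to a good flow within $1/\gamma$ rounds, and
we abandon every branch after that many rounds. Each round branches into
$L^{O(f)}$ options. The running time is thus
$L^{O(f/\gamma)}=L^{O(1/\eps^5)}$.
\end{proof}

\subsection{Proof of the cut lemma}\label{sec:cut}

Let $U$ be the vertex set of $D$. By scaling, we may assume that $a$ is integral.
We may also assume that $a\neq0$, as otherwise there is no multiset $H$ as in the
lemma. Recall from Lemma~\ref{lem:dp} that
\begin{equation}\label{eq:local}
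  a(W)\ge0\qquad\text{for every closed walk $W$ with }s(W)\le\sigma .
\end{equation}
For the analysis, we fix a multiset $H$ with $s(H)\le1$ and $a(H)<0$. We call a
cycle of $H$ \emph{long} if its size exceeds $\sigma/4$. By~\eqref{eq:local}, all
other cycles have non-negative cost, so the long cycles have negative total cost.

The sets in $\mathcal X$ will be balls in certain directed metrics. Each metric
depends on a parameter $\lambda\ge0$, which states how much length corresponds to
one unit of cost.

\begin{definition}
A \emph{$\lambda$-frame} is a pair $(Y,d)$, where $Y\subseteq U$ and $d$ is a
length function on the arcs of $D[Y]$, such that $d\ge s$ and
$d(W)\ge\lambda a(W)$ for every closed walk $W$ in $D[Y]$. Its \emph{balls} are
the sets $\{y\in Y:\dist(v,y)\le t\}$ with $v\in Y$ and $t\ge0$, where $\dist$
denotes the distance in $D[Y]$ with respect to $d$. The frame \emph{fits} $H$ if
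\begin{itemize}
\item all long cycles of $H$ lie in $Y$,
\item $d(H[Y])\le2$, and
\item at most $8/\sigma$ arcs of $H$ leave $Y$.
\end{itemize}
\end{definition}

For example, $(U,s)$ is a $0$-frame that fits $H$. For $\lambda>0$, we construct
frames around a root $r\in U$. Let $a_\lambda:=\lambda a+s$. For $v\in U$, let
$p(v)$ be the minimum of $a_\lambda(W)$ over all walks $W$ from $r$ to $v$ with
$s(W)\le\sigma/2$, or $\infty$ if there is no such walk. Define $q(v)$ in the
same way using walks from $v$ to $r$. Short cycles are non-negative also for
$a_\lambda$, so we can compute these values by Lemma~\ref{lem:dp}. We think of
\[
  \rho(v):=p(v)+q(v)
\]
as the length of a round trip from $r$ to $v$. We say that $(r,\lambda)$
\emph{covers} $H$ if $\rho(v)\le\sigma/8$ for every vertex $v$ on a long cycle of
$H$.

\begin{lemma}\label{lem:frames}
Given $r\in U$ and $\lambda>0$, in polynomial time we can compute at most $|U|$
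many $\lambda$-frames with the following property. If $(r,\lambda)$ covers $H$,
then one of these frames fits $H$, and $\lambda\le1$.
\end{lemma}

\begin{proof}
Let $Y_t:=\{v\in U:\rho(v)\le t\}$ and $B:=Y_{\sigma/4}$. Let $v\in B$. The two
walks that attain $p(v)$ and $q(v)$ form a closed walk $W$ of size at most
$\sigma$. By~\eqref{eq:local}, we have $s(W)\le a_\lambda(W)=\rho(v)\le\sigma/4$.
So each of the two walks can be extended by a size of $\sigma/4$ without
exceeding the limit $\sigma/2$.

A \emph{link} is a walk $Q$ of size at most $\sigma/4$ from a vertex $v\in B$ to
a vertex $v'\in B$. We define $\slack(Q):=a_\lambda(Q)+q(v')-q(v)$. Following $Q$
and then the walk that attains $q(v')$ gives a candidate for $q(v)$, and hence
\begin{equation}\label{eq:slack}
  \slack(Q)\ge0 .
\end{equation}
Let $y$ be a vertex of $Q$. We extend the walk that attains $p(v)$ by the part of
$Q$ before $y$, and the walk that attains $q(v')$ by the part of $Q$ after $y$.
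This shows that
\begin{equation}\label{eq:rho}
  \rho(y)\le p(v)+a_\lambda(Q)+q(v')=\rho(v)+\slack(Q).
\end{equation}

Each arc of $D[B]$ is a link since $\gamma\le\sigma/4$, and we define
$d:=\slack+s$ on these arcs. Then $d\ge s$ by~\eqref{eq:slack}. Along a closed
walk $W$ in $D[B]$ the values of $q$ cancel, so
$d(W)=\lambda a(W)+2s(W)\ge\lambda a(W)$. Therefore, $(Y_t,d)$ is a
$\lambda$-frame for each $t\in[\sigma/8,\sigma/4]$. The sets $Y_t$ are nested and
contain $r$, so there are at most $|U|$ such frames, and we output all of them.

Now suppose that $(r,\lambda)$ covers $H$. Then the long cycles lie in each of
our sets $Y_t$. We cut every cycle $C$ of $H$ that meets $B$ at all of its
vertices in $B$. The pieces are links: if $C$ is long, then they are single arcs,
and otherwise $s(C)\le\sigma/4$. Their slacks sum to $a_\lambda(C)$. This has two
consequences.

First, $a_\lambda(C)\ge0$ for each long cycle $C$. Some long cycle has
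$a(C)\le-1$, and hence $\lambda\le s(C)\le1$.

Second, a cycle of $H$ that misses $B$ is not long and thus has
$a_\lambda(C)\ge0$. So the total slack of all pieces is at most
$a_\lambda(H)\le s(H)\le1$. Every arc of $H[B]$ is a piece by itself, which gives
$d(H[B])\le2$. Finally, consider an arc of $H$ that leaves $Y_t$. It is the first
arc of a piece $Q$, and by~\eqref{eq:rho} its tail $v$ satisfies
$\rho(v)\le t<\rho(v)+\slack(Q)$. For $t$ chosen uniformly from
$[\sigma/8,\sigma/4]$, this has probability at most $8\slack(Q)/\sigma$. Thus,
for some $t$ at most $8/\sigma$ arcs of $H$ leave $Y_t$, and $(Y_t,d)$ fits $H$.
\end{proof}

Next, we show that a fitting frame provides either the desired cut or a root for
a larger value of $\lambda$.

\begin{lemma}\label{lem:doubling}
Let $(Y,d)$ be a $\lambda$-frame that fits $H$, and suppose that none of its
balls splits $H$. Then there is a vertex $r$ such that every vertex of a long
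cycle lies on a closed walk $W$ through $r$ that has at most $3|U|$ arcs and
satisfies
\[
  s(W)\le\sigma/16\qquad\text{and}\qquad\lambda a(W)\le\sigma/32 .
\]
\end{lemma}

\begin{proof}
We call a subpath $S$ of a long cycle \emph{dense} if $s(S)\ge\gamma$ and
$d(S)\le\delta$. A vertex is an \emph{anchor} if one dense path ends in it and
another one starts in it.

\paragraph{Anchors are close to each other.}
We claim that $\dist(v,v')\le3\delta$ for all anchors $v,v'$. Suppose not. Let
$S$ be a dense path that starts in $v$, and let $S'$ be a dense path that ends in
$v'$. Every vertex of $S$ is at distance at most $\delta$ from $v$, and every
vertex of $S'$ is at distance more than $2\delta$ from $v$. So for each
$t\in[\delta,2\delta]$, the ball $X_t$ of radius $t$ around $v$ contains $S$ and
is disjoint from $S'$. An arc of $H[Y]$ leaves $X_t$ only for those $t$ in an
interval whose length is at most the $d$-length of the arc. Since $d(H[Y])\le2$,
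there is a $t$ for which at most $2/\delta$ arcs of $H[Y]$ leave $X_t$. Any other
arc of $H$ that leaves $X_t$ also leaves $Y$. In total, at most
$2/\delta+8/\sigma\le f$ arcs of $H$ leave $X_t$. Hence $X_t$ splits $H$, a
contradiction.

\paragraph{Anchors are frequent.}
We claim that every subpath $P$ of a long cycle with $s(P)\ge\beta$ has an anchor
in its interior. We repeatedly cut off from $P$ a minimal initial part of size at
least $\gamma$. Each part has size less than $2\gamma$, so we obtain at least
$\beta/(2\gamma)=4/\delta$ parts. We form $2/\delta$ disjoint pairs of
consecutive parts. Since $d(P)\le2$, one pair has total length at most $\delta$.
Both of its parts are dense, so the vertex between them is an anchor.

\paragraph{The closed walks.}
In the same greedy way, we partition each long cycle into subpaths of size
between $\beta$ and $3\beta$, where the last subpath absorbs the remainder. This
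gives at least two subpaths per cycle and at most $1/\beta$ subpaths in total. We
mark one anchor in the interior of each of them. The marks cut the long cycles
into paths of size at most $6\beta$, which we call \emph{chunks}.

Let $r$ be any anchor. For each marked anchor $v$, choose a path $P_v$ from $r$
to $v$ and a path $P'_v$ from $v$ to $r$ in $D[Y]$, both of length at most
$3\delta$. Since $d\ge s$, their sizes are at most $3\delta$ as well. For a chunk
$Q$ from $v$ to $v'$, let $W_Q$ be the closed walk formed by $P_v$, $Q$, and
$P'_{v'}$. It has at most $3|U|$ arcs, and
\[
  s(W_Q)\le6\beta+6\delta\le12\beta\le\sigma/16 .
\]
In particular, $a(W_Q)\ge0$ by~\eqref{eq:local}. Each mark is the start of one
chunk and the end of another one. So the walks $W_Q$ together consist of the long
cycles and of one closed walk $P_vP'_v$ for each mark. The long cycles have
negative total cost, and $\lambda a(P_vP'_v)\le d(P_vP'_v)\le6\delta$. We obtain
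\[
  \sum_Q\lambda a(W_Q)\le\frac{6\delta}{\beta}=6\beta\le\frac{\sigma}{32}.
\]
All terms of this sum are non-negative, so each of them is at most $\sigma/32$.
\end{proof}

We now prove the cut lemma. Let $\lambda_0:=\sigma/(48\,|U|\,\|a\|_\infty)$ and
$\lambda_i:=2^i\lambda_0$. Consider the $0$-frame $(U,s)$ and the frames of
Lemma~\ref{lem:frames} for all $r\in U$ and all $i$ with $\lambda_i\le1$. Let
$\mathcal X$ consist of all balls of these frames. There are polynomially many
frames, each with at most $|U|^2$ balls, and none of them depends on $H$.

Suppose that no set in $\mathcal X$ splits $H$. We apply
Lemma~\ref{lem:doubling} to $(U,s)$ and obtain a vertex $r_0$. Each of the
resulting walks $W$ has at most $3|U|$ arcs, so $\lambda_0a(W)\le\sigma/16$ and
thus $a_{\lambda_0}(W)\le\sigma/8$. If $v$ is a vertex of $W$, then the parts of
$W$ before and after $v$ are candidates for $p(v)$ and $q(v)$. Hence
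$(r_0,\lambda_0)$ covers $H$.

Now assume that $(r_i,\lambda_i)$ covers $H$. By Lemma~\ref{lem:frames}, we have
$\lambda_i\le1$, and one of our $\lambda_i$-frames fits $H$. We apply
Lemma~\ref{lem:doubling} to this frame and obtain a vertex $r_{i+1}$ and walks
$W$ with
\[
  a_{\lambda_{i+1}}(W)=2\lambda_ia(W)+s(W)\le\sigma/8 .
\]
As before, it follows that $(r_{i+1},\lambda_{i+1})$ covers $H$. By induction,
$\lambda_i\le1$ for all $i\ge0$, which is absurd. This completes the proof of
Lemma~\ref{lem:cut}.

\subsection{Local search along short cycles}\label{sec:search}

It remains to prove Lemma~\ref{lem:search}. Apart from good flows, the search
visits two types of flows. We call a flow $x$
\begin{itemize}
\item \emph{expensive} if $c(x)>z$ and $w(x)<(1+\eps)k$, in which case we set
$\kappa:=(1+\eps)k$, and
\item \emph{light} if $c(x)\le z$ and $w(x)<(1-3\eps)k$, in which case we set
$\kappa:=(1-2\eps)k$.
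\end{itemize}
We start with a flow of minimum weight. If there is no flow, or if its weight
exceeds $k$, then there is no target. Otherwise, it is good, expensive, or light.
We stop as soon as we have a good flow.

Let the current flow $x$ be expensive or light. We define the multiplier
\[
  \nu=\nu(x):=\frac{c(x)-z-\frac12}{\kappa-w(x)} .
\]
The denominator is positive. So $\nu>0$ if $x$ is expensive, and $\nu<0$ if $x$
is light. Let $c_\nu:=c+\nu w$. By the choice of $\nu$, we have
$c_\nu(x)=z+\frac12+\nu\kappa$. In both cases, every target $x^*$ satisfies
$\nu w(x^*)\le\nu\kappa-|\nu|\eps k$, and therefore
\begin{equation}\label{eq:gap}
  c_\nu(x^*)-c_\nu(x)<-|\nu|\,\eps k .
\end{equation}

Let $\eta:=|\nu|\eps k/m$. For an arc of $D_x$ that belongs to the edge $e$ and
has residual capacity $\res$, we define its cost $a$ to be
\[
  (c_\nu)_e+\eta/\res\quad\text{if it is a forward arc,}\qquad
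  -(c_\nu)_e+\eta/\res\quad\text{if it is a backward arc.}
\]
A decomposition $H$ of $x^*-x$ uses at most $m$ different arcs, each at most as
often as its residual capacity. Together with~\eqref{eq:gap}, this gives
$a(H)<-|\nu|\eps k+m\eta=0$. Using Lemma~\ref{lem:dp}, we look for a cycle $C$
with $s(C)\le\sigma$ and $a(C)<0$. If there is none, we are in case c) of
Lemma~\ref{lem:search}.

Otherwise, let $\mu$ be the smallest residual capacity on $C$, and consider the
flows $x_j:=x+j\chi(C)$ for $j=0,\dots,\mu$. From $a(C)<0$ we get
$c_\nu(\chi(C))<-\eta/\mu$, which means that
\begin{equation}\label{eq:progress}
  c(x_j)-z-\tfrac12\ \le\ \nu\cdot(\kappa-w(x_j))-j\eta/\mu .
\end{equation}

\paragraph{The type changes.}
Suppose that some $x_j$ does not have the type of $x$, and let $j$ be minimal. We
can compute $j$ directly since the types are defined by linear inequalities. We
continue with $x_j$. By~\eqref{eq:step}, we have $w(x_j)\le w(x_{j-1})+\eps k$.

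If $x$ is expensive, then $w(x_j)<(1+2\eps)k$. Moreover, $c(x_j)\le z$. For
$w(x_j)\ge\kappa$ this follows from~\eqref{eq:progress} and integrality, and for
$w(x_j)<\kappa$ it holds because $x_j$ is not expensive. So $x_j$ is good or
light.

If $x$ is light, then $w(x_j)<\kappa$. Since $\nu<0$,
Inequality~\eqref{eq:progress} gives $c(x_j)\le z$. As $x_j$ is not light, it is
good. Thus, the type changes at most twice before we stop.

\paragraph{The type stays the same.}
Otherwise, we continue with $x_\mu$. We have $0<\kappa-w(x_\mu)\le2k$, and
dividing~\eqref{eq:progress} by this number yields
\[
  \nu(x_\mu)\ \le\ \nu-\frac{\eta}{2k}\ =\ \nu-\frac{\eps}{2m}\,|\nu| .
\]
So $|\nu|$ decreases geometrically as long as the flow is expensive, and it
increases geometrically as long as the flow is light. The numerator of $\nu$ has
absolute value between $\frac12$ and $|z|+1+\sum_e|c_e|u_e$. The denominator is a
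positive multiple of $\eps$ and at most $2k$. Hence, the number of iterations is
polynomial in $L$ and $1/\eps$. This completes the proof of
Lemma~\ref{lem:search}, and with it the proof of Theorem~\ref{thm:main}.

\section{Several budgets}\label{sec:several}

The cut lemma does not depend on where the costs and sizes come from. In this
section, we combine it with a different local search in order to handle any
number of constraints, at the price of an additive error. All norms and distances
in this section are Euclidean.

\begin{theorem}\label{thm:several}
Consider a bipartite multigraph with $n$ vertices in which each edge has a cost
$c_e\in\Z$ and a vector $w_e\in\Q^R$ with $\|w_e\|\le1$. Let $K\subseteq\mathbb
R^R$ be an axis-parallel box with rational bounds, where $R$ is part of the
input. Suppose that there is a perfect matching $M^*$ with $w(M^*)\in K$, and let
$M^*$ be a cheapest one. For any $\eps\in(0,1]$, a deterministic algorithm
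computes in time $L^{O(1/\eps^{10})}$ a perfect matching $M$ with
$c(M)\le c(M^*)$ and $\dist(w(M),K)\le\eps n$.
\end{theorem}

\begin{proof}
We assume that $1/\eps\in\Z$ and prove the bound $2\eps n$. By binary search as
in Section~\ref{sec:scheme}, it suffices to find a matching of cost at most $z$
within this bound whenever we are given an integer $z\ge c(M^*)$. Let
$\sigma:=\eps^2/4$, and define $\gamma$ and $f$ from $\sigma$ as before. If
$n<1/\gamma$, we enumerate all perfect matchings. Otherwise, we give \emph{every}
residual arc the size $1/n\le\gamma$. For a perfect matching $M$, a
decomposition $H$ of the difference between $M^*$ and $M$ consists of
vertex-disjoint cycles. Hence $s(H[X])\le|X|/n$ for each $X\subseteq V$, which
replaces~\eqref{eq:size}.

We use the same rounds of guesses as in the proof of Lemma~\ref{lem:decision}.
Now every part that we create has at least $\gamma n$ vertices. So again there
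are at most $1/\gamma$ rounds, and the running time is
$L^{O(f/\gamma)}=L^{O(1/\eps^{10})}$. We only have to replace
Lemma~\ref{lem:search}.

Let $\phi(M):=\dist(w(M),K)^2/n^2$. We start with any perfect matching $M$ of the
current instance. If there is none, or if $\phi(M)>1$, then $M^*$ is not feasible
for this instance and we abandon the branch. We stop as soon as $c(M)\le z$ and
$\phi(M)\le4\eps^2$. Otherwise, we define
\[
  \alpha:=0\quad\text{if }\phi(M)\ge\eps^2,\qquad\qquad
  \alpha:=\frac{\eps^2-\phi(M)}{c(M)-z}>0\quad\text{if }\phi(M)<\eps^2 .
\]
In both cases, $\alpha(c(M)-z)+\phi(M)\ge\eps^2$. Let $y$ be the point of $K$
closest to $w(M)$, and let $g_e:=2\langle w(M)-y,w_e\rangle/n^2$. For every
perfect matching $M'$, expanding $\|w(M')-y\|^2$ gives
\begin{equation}\label{eq:smooth}
  \phi(M')\le\phi(M)+g(M')-g(M)+\|w(M')-w(M)\|^2/n^2 .
\end{equation}
Since $K$ is convex, we have $\langle w(M)-y,\,w(M^*)-y\rangle\le0$, and thus
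$g(M^*)-g(M)\le-\phi(M)$. We give the forward or backward arc of an edge $e$ the
cost $a:=\pm(\alpha c_e+g_e)+2\sigma/n$, respectively. Then
\[
  a(H)\le-\alpha(c(M)-z)-\phi(M)+2\sigma\le-\eps^2+\eps^2/2<0 .
\]
If no cycle of size at most $\sigma$ is negative, we can therefore apply the cut
lemma. Otherwise, let $C$ be such a cycle and continue with the matching $M'$
obtained by exchanging along $C$. The last term of~\eqref{eq:smooth} is at most
$s(C)^2\le\sigma s(C)$, so
\begin{equation}\label{eq:descent}
  \alpha c(M')+\phi(M')\ \le\ \alpha c(M)+\phi(M)+a(C)-\sigma s(C)
  \ \le\ \alpha c(M)+\phi(M)-\sigma/n .
\end{equation}

As long as $\alpha=0$, each step reduces $\phi$ by at least $\sigma/n$. Now let
$\alpha>0$. If $c(M')\le z$, then we stop, because
$\sqrt{\phi(M')}\le\sqrt{\phi(M)}+\sigma\le2\eps$. Otherwise,
\eqref{eq:descent} reads $0<\alpha(c(M')-z)\le\eps^2-\phi(M')-\sigma/n$. Hence
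$\phi(M')<\eps^2$, and the next value $\alpha'$ satisfies
$\alpha\le(1-\sigma/n)\alpha'$. All values of $\alpha$ are at most $1$ and have
polynomial encoding length. So the search ends after polynomially many steps.
\end{proof}

\section{Applications and extensions}

In this section, we first return to the upgrade problems of~\cite{ARWWZ}. We
then state consequences for exact matching and for disjoint paths, and we close
with the limits of our results. Throughout, $\eps>0$ is fixed, all algorithms
are deterministic, and rational numbers are scaled to integers.

\subsection{Assignment and scheduling with upgrades}

Consider suppliers and customers where only some pairs may be matched. Both
suppliers and customers can be upgraded, each at an individual non-negative
price, and the total price may be at most $k$. The cost of a pair is an arbitrary
non-negative number that depends on the pair and on which of the two are
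upgraded. We introduce four parallel edges for each allowed pair, one for each
choice of upgrades, and we add dummy customers for the unused suppliers. Every
vertex is matched exactly once, so both the total cost and the total price are
linear functions of the matching.

By Corollary~\ref{cor:ptas}~a), with the price as $c$ and the cost as $w$, this
problem has a PTAS. By Corollary~\ref{cor:ptas}~b), with the roles exchanged, we
can also attain the optimal cost at a total price of at most $(1+\eps)k$. This
includes the variants from~\cite{ARWWZ} with a non-complete graph and with
upgrades on both sides. In their third variant, the suppliers are partitioned
into groups, and each group has its own bound on the number of upgrades. Here we
let $w_e$ be the unit vector of the group if $e$ upgrades its supplier, and $0$
otherwise. For any number of groups, Theorem~\ref{thm:several} attains the
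optimal cost while exceeding no bound by more than $\eps n$.

Next, consider jobs on unrelated machines. Job $j$ takes time $p_{ij}$ on machine
$i$, or time $q_{ij}$ if we pay its upgrade price. We want to minimize the sum of
the completion times subject to a budget for the upgrades. Damerius, Kling, Li,
Xu, and Zhang~\cite{DKLXZ} gave a PTAS for a single machine.

\begin{corollary}
Minimizing the total completion time with an upgrade budget has a PTAS on any
number of unrelated machines.
\end{corollary}

\begin{proof}
We use the classical reduction to the assignment problem~\cite{BCS}. Placing job
$j$ in the $t$-th position from the end of machine $i$ contributes $tp_{ij}$ or
$tq_{ij}$ to the objective. So we match jobs to positions with these costs. Every
schedule without idle time gives an assignment of the same cost. Every assignment
gives a schedule of at most the same cost, by closing the gaps between used
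positions.
\end{proof}

\subsection{Exact matching and disjoint paths}

Let $w$ indicate the red edges of a bipartite graph. Then Theorem~\ref{thm:main}
yields the following.

\begin{corollary}\label{cor:exact}
Consider a bipartite graph with red and blue edges and binary encoded costs that
has a perfect matching with exactly $k$ red edges. In polynomial time we can
compute a perfect matching that has between $(1-\eps)k$ and $(1+\eps)k$ red edges
and is at most as expensive as every perfect matching with exactly $k$ red edges.
\end{corollary}

If $c$ also indicates the red edges, we obtain a PTAS for maximizing the number
of red edges subject to using at most $k$ of them. This is the problem for which
the ratio $3$ was shown in~\cite{DEW}.

In the disjoint restricted shortest paths problem~\cite{GLSL}, we are given a
digraph with non-negative costs and delays. We seek a given number of
edge-disjoint paths between two vertices with minimum total cost, subject to a
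bound on their total delay. This is a flow problem with unit capacities, and
removing cycles from a flow increases neither the cost nor the delay. So
Corollary~\ref{cor:ptas}~a) applies.

\begin{corollary}
The disjoint restricted shortest paths problem has a PTAS that obeys the delay
bound, even if the number of paths is part of the input.
\end{corollary}

\subsection{Limits of the results}

Unless P${}={}$NP, Theorem~\ref{thm:main} cannot hold with $\eps=0$, since this
would solve the knapsack problem. It also cannot be extended to two cost
functions that are both preserved exactly~\cite{GZ}. A running time polynomial in
$1/\eps$ is not ruled out. With $\eps<1/k$ in Corollary~\ref{cor:exact}, it would
solve minimum-cost exact matching in bipartite graphs in polynomial time. In our
algorithm, the only super-polynomial dependence on $1/\eps$ comes from the
guesses in the proof of Lemma~\ref{lem:decision}.

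We leave open whether the error in Theorem~\ref{thm:several} can be made relative
to the budgets when their number is constant. We also leave open whether our
results hold for perfect matchings in general graphs. There, a closed alternating
walk need not decompose into alternating cycles, which we use in
Lemma~\ref{lem:dp}.

\appendix

\section{Deferred proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
Let $U$ be the vertex set of $D$. For vertices $v,v'$ and integers
$0\le i\le|U|$ and $0\le j\le\sigma N$, let $T(v,v',i,j)$ be the minimum cost of
a walk from $v$ to $v'$ with exactly $i$ arcs and size exactly $j/N$. We compute
these values, and walks that attain them, in the order of increasing $i$ by
trying all choices for the last arc.

Every closed walk decomposes into cycles. Since sizes are non-negative, none of
these cycles has a larger size than the walk. So a negative closed walk of size
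at most $\sigma$ contains a negative cycle of size at most $\sigma$. Hence, such
a cycle exists if and only if some entry $T(v,v,i,j)$ is negative, and we can
extract it from the corresponding walk.

Suppose that there is no such cycle. Then all closed walks of size at most
$\sigma$ have non-negative cost. Removing a cycle from a walk of size at most
$\sigma/2$ therefore increases neither its size nor its cost. So among the
cheapest such walks between two given vertices there is a path. It has fewer than
$|U|$ arcs and is thus found in the table.
\end{proof}

\end{document}
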